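\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\psp}{\vspace{0.4cm}}
\newcommand{\pse}{\vspace{0.2cm}}
\begin{document}

\begin{center}{\Large\bf Polynomial Identities and\\[4pt]
Simple Lie Algebras of Cartan Type}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every Lie algebra of vector fields in finitely many variables satisfies a
standard identity. We prove the converse for simple Lie algebras of
characteristic 0. Such an algebra with a standard identity is finite-dimensional
over its centroid, or becomes after an extension of scalars a dense subalgebra of
a formal Lie algebra of Witt, Special, Hamiltonian or Contact type. The same
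conclusion follows from any identity that is not a consequence of
$[[[x_1,x_2],x_3],[[x_4,x_5],x_6]]=0$. No grading, filtration or finite generation
is assumed. It follows that the codimensions $c_m$ of a simple Lie algebra are
either exponentially bounded or satisfy $c_{m+1}\geq\sqrt{m!}$ for all $m$.
\end{abstract}

\section{Introduction}

The Lie algebras of Witt, Special, Hamiltonian and Contact type come from Cartan's
work [C] on infinite transformation groups. Many more simple Lie algebras arise
when the polynomials in their definition are replaced by other commutative algebras
with commuting derivations; see Osborn [O], Djokovic and Zhao [DZ], Passman [P] and
Xu [X]. The isomorphism problem for Xu's algebras was solved in [SXZ] for the Witt
type, and by Su and Xu [SX] for the divergence-free type. In all this work a
realization by derivations is given in advance. The converse problem is to
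recognize from the bracket alone that a simple Lie algebra has such a realization.
Cartan's classification presupposes a subalgebra of finite codimension, and
Mathieu's [M] presupposes a $\mathbb{Z}$-grading of finite growth. An intrinsic
property shared by all Lie algebras of vector fields in finitely many variables,
including the nongraded algebras of [SX], is the {\it standard identity}
\begin{equation}\label{st}
\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,
\ad x_{\sigma(1)}\cdots\ad x_{\sigma(N)}(y)=0
\end{equation}
for some $N$. We shall prove that this property characterizes them among simple
Lie algebras.

The model for such a result is Kaplansky's theorem [K] that a simple associative
algebra with a polynomial identity is finite-dimensional over its center. For Lie
algebras the closest earlier work is due to Razmyslov. He described the simple
algebras satisfying (\ref{st}) with $N=4$ [R1], and Pogudin and Razmyslov [PR]
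treated prime algebras with the same identity. In [R2] he proved that a
{\it finitely generated} Lie algebra over an algebraically closed field of
characteristic 0 that satisfies {\it all} the identities of the Witt algebra of rank
$n$ has a proper subalgebra of finite codimension, and that its infinite-dimensional
simple quotients embed in the formal Witt algebra. His book [R3] gives an account of
this theory. Identities combined with an algebraic adjoint representation or with
local finiteness were studied by Zelmanov [Z2] and by Bahturin and Strade [BS].

We now fix the notation. All fields have characteristic 0, and $\F$ is the ground
field. Simple Lie algebras are nonabelian. The centroid of a simple Lie algebra is a
field, over which the algebra is central simple, and central simplicity is preserved
by extension of scalars (cf.\ [J, Chapter X]). For a field $\K$, put
$${\cal W}_n(\K)=\sum_{i=1}^n\K[[t_1,\dots,t_n]]\,\partial_{t_i}.$$
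Let ${\cal S}_n(\K)$, ${\cal H}_n(\K)$ and ${\cal K}_n(\K)$ be its subalgebras of
divergence-free, Hamiltonian and contact vector fields. They carry the
$(t_1,\dots,t_n)$-adic topology.

The {\it codimension} $c_m(L)$ of a Lie algebra $L$ is the dimension of the space of
maps $L^m\to L$ given by multilinear Lie polynomials. The identity
\begin{equation}\label{an}
[[[x_1,x_2],x_3],[[x_4,x_5],x_6]]=0
\end{equation}
defines the solvable variety ${\bf AN}_2$ studied by Volichenko [V]. Our result is
the following.
\psp

{\bf Main Theorem}. {\it For a simple Lie algebra $L$ over $\F$ with centroid $C$,
the following conditions are equivalent.
\begin{itemize}
\item[(1)] $L$ satisfies an identity that is not a consequence of (\ref{an}).
\item[(2)] $L$ satisfies a standard identity.
\item[(3)] There is a constant $a$ such that $c_m(L)\leq a^m$ for all $m$.
\item[(4)] $L$ embeds in ${\cal W}_n(\K)$ for some $n$ and some field $\K\supset\F$.
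\item[(5)] Either $\dim_CL<\infty$, or there is a field $\K\supset C$ such that
$\K\otimes_CL$ is isomorphic to a dense subalgebra of ${\cal W}_n(\K)$,
${\cal S}_n(\K)$, ${\cal H}_n(\K)$ or ${\cal K}_n(\K)$.
\end{itemize}
In (5) we have $n\leq 2d+1$ if $L$ satisfies a nontrivial identity of degree $d$.
If the conditions fail, then $c_{m+1}(L)\geq\sqrt{m!}$ for all $m$.}
\psp

We do not settle the case of a completely arbitrary identity. What remains open is
whether a simple Lie algebra can have nontrivial identities that are all
consequences of (\ref{an}).

The essential point is to produce a subalgebra of finite codimension from (1), and
we argue by contradiction. In Section 2 we show that the multiplication algebra of
a counterexample is spanned by products of bounded length. In Section 3 we derive
approximate linear relations from a count of codimensions. In Section 4 we exclude
elements $y\neq0$ with $(\ad y)^3=0$. These results are combined in Section 5.

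\section{Structure of the Multiplication Algebra}

In characteristic 0 every identity is equivalent to a system of multilinear ones.
These are inherited by subalgebras, quotients, direct products and tensor products
with commutative algebras. Until Theorem 5.2 we fix a multilinear Lie polynomial
$\varphi$ over $\F$, of degree $d\geq3$, such that $\varphi=0$ is not a consequence
of (\ref{an}).

Let $\ff$ be the free Lie algebra on a countable set of letters, and let $V$ be
the span of the letters. Put $\ff^3=[[\ff,\ff],\ff]$ and
$\fn=\ff/\ff^3=V\oplus\Lambda^2V$. The consequences of (\ref{an}) form the ideal
$[\ff^3,\ff^3]$. By Shmel'kin's theorem [Sh], the assignment $x_i\mapsto x_i+e_i$
embeds $\ff/[\ff^3,\ff^3]$ in the semidirect product of $\fn$ with the free
$U(\fn)$-module on the $e_i$. Hence, after renumbering the variables,
\begin{equation}\label{phi}
\varphi=f(\ad x_1,\dots,\ad x_{d-1})(x_d),
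\end{equation}
where $f$ is a multilinear associative polynomial with nonzero image in $U(\fn)$.

Call a central simple Lie algebra over a field $\K\supset\F$ {\it wild} if it
satisfies $\varphi=0$ and none of its scalar extensions has a proper subalgebra of
finite codimension. Our goal is to show that wild algebras do not exist.

For a subalgebra $L_0$ of finite codimension in a Lie algebra $L$, put
\begin{equation}\label{fil}
L_{j+1}=\{x\in L_j\mid [x,L]\subset L_j\}.
\end{equation}
These are subalgebras of finite codimension, and their intersection is an ideal.
\psp

{\bf Lemma 2.1}. {\it Let $L$ be wild over $\K$, and let $\K'\supset\K$ be a field.

(i) $L$ is infinite-dimensional, $\K'\otimes L$ is wild, and every
finite-dimensional representation of $L$ over $\K'$ is trivial.

(ii) For a nonzero linear form $\lambda$ on $\K'\otimes L$, the bilinear form
$\lambda([x,y])$ has infinite rank.

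(iii) A central simple Lie algebra $L'$ over $\K'$ that satisfies $\varphi=0$ and
contains $L$ as a $\K$-subalgebra is wild.

(iv) $L$ has a finitely generated subalgebra that is not solvable.}
\psp

{\it Proof}. Part (i) is immediate. In (ii) the radical of the form is a subalgebra,
and it is proper because $L=[L,L]$.

For (iii), suppose that $\K''\otimes_{\K'}L'$ has a proper subalgebra of finite
codimension. The terms of its filtration (\ref{fil}) have zero intersection, so one
of them does not contain $L$. Its preimage in $\K''\otimes_{\K}L$ is a proper
subalgebra of finite codimension, which is impossible.

For (iv), take $z=[x,y]\neq0$. By simplicity there is a finitely generated
subalgebra $H$ such that $x$ and $y$ lie in the ideal $I$ of $H$ generated by $z$.
Then $I=[I,I]\neq0$.$\qquad\Box$
\psp

Let $M(L)$ be the unital associative algebra generated by $\ad L$. Denote by
$M^+(L)$ the span of the nonempty products of inner derivations, and by $M_k(L)$ the
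span of the products of at most $k$ of them. The associated graded algebra
$\operatorname{gr}M(L)$ is a quotient of the symmetric algebra $S(L)$. If $L$ is
central simple, then $M^+(L)$ is dense in $\operatorname{End}L$ by Jacobson's density
theorem.

A {\it matching polynomial} of degree $n$ is a commutative expression
\begin{equation}\label{mp}
p(x_1,\dots,x_n)=\sum_{\pi}\alpha_\pi\prod_{\{i<j\}\in\pi}[x_i,x_j]
\prod_{l\ \rm unmatched}x_l,
\end{equation}
where $\pi$ runs over the sets of disjoint pairs in $\{1,\dots,n\}$. It is nonzero if
some $\alpha_\pi\neq0$. For $x_i\in L$ its value is an element of $S(L)$. These
polynomials are close to the customary polynomials of Farkas [F], and the next lemma
is an analogue of his reduction of Poisson identities. Here only elements of $L$ may
be substituted.
\psp

{\bf Lemma 2.2}. {\it If $L$ satisfies $\varphi=0$, then all the values of some
nonzero matching polynomial vanish in $\operatorname{gr}M(L)$.}
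\psp

{\it Proof}. The polynomial $f$ in (\ref{phi}) vanishes on $\ad L$. Filter $U(\fn)$ by
the degree in $V$, so that the graded algebra is $S(V)\otimes S(\Lambda^2V)$.
Commutation with a new letter $x$ acts on the leading term of $f$ as the derivation
$x_i\mapsto[x,x_i]$. This derivation does not kill a nonzero term of positive degree
in $V$. After several such commutations we may therefore assume that $f$ is
multilinear of degree $n$, vanishes on $\ad L$, and has a nonzero image
$f_0\in S(\Lambda^2V)$ in $U(\fn)$.

Take new letters $y_1,\dots,y_n$. Let ${\rm Alt}$ denote alternation in each of the
$n$ pairs $\{x_i,y_i\}$, and put
$$g={\rm Alt}\,\big(f(x_1,\dots,x_n)\,y_1\cdots y_n\big)\in U(\ff).$$
Then $g$ vanishes on $\ad L$. Its preimage $\tilde g$ under the symmetrization map
$S(\ff)\to U(\ff)$ is multilinear and skew in each pair. Decompose $\tilde g$
according to the set of letters that occur as factors of length one. A component for
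which this set contains both $x_i$ and $y_i$ is symmetric as well as skew in them, so
it is zero.

Thus every monomial of $\tilde g$ has at most $n$ factors of length one, and hence at
most $3n/2$ factors in all. If it has exactly $3n/2$ factors, then $n$ of them are
letters and the others have length two. So the part $p$ of $\tilde g$ with $3n/2$
factors is a matching polynomial. Its values vanish in $\operatorname{gr}M(L)$,
because $g$ vanishes on $\ad L$. Comparing the terms of degree $n$ in $V$ in $U(\fn)$
gives $p={\rm Alt}(f_0\,y_1\cdots y_n)$. The monomials of $p$ with unmatched letters
$y_1,\dots,y_n$ add up to $f_0\,y_1\cdots y_n$, so $p\neq0$.$\qquad\Box$
\psp

From now on $\Lambda=\Lambda_0\oplus\Lambda_1$ denotes the Grassmann algebra on odd
generators $\theta_i,\theta'_i$ $(i\geq1)$.
\psp

{\bf Lemma 2.3}. {\it Let $L$ be wild over $\K$, let $p$ be a nonzero matching
polynomial, and let $B$ be the quotient of $S(L)$ by the ideal generated by the values
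of $p$. Then the image of $L$ generates a nilpotent ideal of $B$.}
\psp

{\it Proof}. The algebra $L$ acts on $B$ by derivations. We use induction on the
degree of $p$. If no bracket occurs in $p$, the assertion is clear. Otherwise,
after renumbering,
\begin{equation}\label{split}
p=[x_1,x_2]\,p'(x_3,\dots,x_n)+p'',\qquad p'\neq0,
\end{equation}
where $x_1$ and $x_2$ lie in different factors in every monomial of $p''$. The values
of $p'$ generate an $L$-stable ideal $P$ of $B$. By induction, $P$ contains a power of
the ideal $LB$. So it suffices to prove that $P^mL=0$ for some $m$.
\pse

{\it Claim 1}. Every element of $L$ is nilpotent in $B$.
\pse

Otherwise some homomorphism from $B$ to a field $\K'$ gives a nonzero linear form
$\lambda$ on $\K'\otimes L$. Choose $y$ with $\lambda(y)=1$, and $\pi$ with
$\alpha_\pi\neq0$. By Lemma 2.1(ii), the form $\lambda([\cdot,\cdot])$ has arbitrarily
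many mutually orthogonal hyperbolic pairs in $\ker\lambda\cap y^\perp$. Substitute
such pairs for the pairs of $\pi$, and $y$ for the unmatched variables. Under
$\lambda$, the monomial of (\ref{mp}) indexed by $\pi$ is nonzero and all the others
vanish. This is a contradiction.
\pse

{\it Claim 2}. For $h\in L$, the space $\K h+[L,h]+[L,[L,h]]$ generates a nilpotent
ideal of $B$.
\pse

If $b^N=0$ and $D$ is a derivation of $B$, then $b^{N-i}(Db)^{2i-1}=0$ for
$1\leq i\leq N$, by induction on $i$. Let $h^N=0$. Then $[z,h]^{2N}=0$ for all
$z\in L$. By polarization, the ideal $I(h)$ generated by $\K h+[L,h]$ is nilpotent.
Put $q(z,z')=[z,[z',h]]$. Then $q(z,z)^{4N}=0$, and $q$ is symmetric modulo $I(h)$.

We show that for some $m$ all the $m\times m$ determinants $\det(q(z_i,z'_j))$ vanish
in $B$. If not, choose a nonzero one for every $m$, and put
$X_m=\sum z_i\otimes\theta_i$ and $X'_m=\sum z'_j\otimes\theta'_j$. The $m$th power of
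$[X_m,[X'_m,h]]$ in $B\otimes\Lambda_0$ is nonzero. The sequences $X=(X_m)$ and
$X'=(X'_m)$ are odd elements of the Lie superalgebra
$\fL=\prod_m(L\otimes\Lambda)$, and $y=[X,[X',h]]$ is not nilpotent in the
supercommutative algebra $\prod_m(B\otimes\Lambda)$. So there is a homomorphism
$\lambda$ from the latter algebra to a field $\K'$ with $\lambda(y)\neq0$. It kills
all odd elements.

Consider the symmetric form $\beta(U,U')=\lambda([U,U'])$ on $\K'\otimes_\K\fL_1$. For
$a\in L$, the elements of $[a,\fL_0]$ are nilpotent because $I(a)$ is nilpotent.
Hence $\beta$ is $L$-invariant. The relation $p=0$ holds for homogeneous elements of
$\fL$, with the usual signs attached to its monomials. If $\beta$ had infinite rank,
we could substitute mutually orthogonal nonisotropic vectors for the pairs of $\pi$,
using one vector twice in each pair, and $y$ for the unmatched variables. Again only
the monomial indexed by $\pi$ would survive. So $\beta$ has finite rank. By
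Lemma 2.1(i), $L$ acts trivially on the quotient by the radical of $\beta$. This gives
$\lambda(y)=\beta(X,[X',h])=0$, a contradiction.

Now let $U\subset L$ be a subspace with basis $z_1,\dots,z_r$, where $r\geq m$. The map
$q$ induces a homomorphism $S(S^2U)\to B/I(h)$. Its kernel contains the $GL(U)$-stable
ideal $\mathfrak a$ generated by the $m\times m$ minors and the elements $(z^2)^{4N}$,
$z\in U$. The highest weight vectors of $S(S^2U)$ are the monomials in the leading
principal minors [GW, \S5.7]. Those outside $\mathfrak a$ therefore lie in $S(S^2U_0)$,
where $U_0$ is spanned by $z_1,\dots,z_{m-1}$. The space $S^2U_0$ is spanned by at most
$m^2$ squares, so these vectors have degree less than $4Nm^2$. Thus $\mathfrak a$
contains everything of degree $4Nm^2$. This bound does not depend on $U$, and the claim
follows.
\pse

By Lemma 2.1(iv), choose a nonsolvable subalgebra $H$ with generators
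$h_1,\dots,h_s$. Let $I_1$ be the ideal of $B$ generated by $H+[L,H]$, and $I_2$ the
ideal generated by $H+[L,H]+[L,[L,H]]$. The Jacobi identity gives
$[L,H]\subset\sum_i[L,h_i]$, so $I_2$ is nilpotent by Claim 2. Put
$$J_k=\sum_{2i+j=k}I_1^{\,i}I_2^{\,j}.$$
These ideals decrease, vanish for large $k$, and satisfy $J_kJ_l\subset J_{k+l}$.
The derivations from $L$ map $J_k$ into $J_{k-1}$. Define the subspaces
$$L(k)=\{u\in L\mid P^m(\K u+[L,u])\subset J_k\mbox{ for some }m\}.$$
Then $H\subset L(2)$.

Let $u,v\in L(k)$. Substituting $x_1=u$ and $x_2=v$ in (\ref{split}), we get
$P^m[u,v]\subset J_{2k}$ for some $m$. Since $P^m$ is $L$-stable, it follows that
$P^m[L,[u,v]]\subset J_{2k-1}$. Hence $[L(k),L(k)]\subset L(2k-1)$, and the $j$th
derived algebra of $H$ lies in $L(2^j+1)$. As $H$ is not solvable, there are $m$ and a
nonzero $a\in L$ with $P^ma=0$. For this $m$, the elements of $L$ killed by $P^m$ form
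an ideal of $L$. Therefore $P^mL=0$.$\qquad\Box$
\psp

Lemmas 2.2 and 2.3 together give the result of this section.
\psp

{\bf Theorem 2.4}. {\it If $L$ is wild, then $M(L)=M_k(L)$ for some $k$.}

\section{Small Multilinear Maps}

Let $U$ and $W$ be vector spaces over $\K$. We call a multilinear map $g:U^n\to W$
{\it small} if there are finitely many scalar multilinear forms, each in a nonempty
subset of the $n$ variables, such that $g$ vanishes wherever all these forms vanish.
For $n=0$ this means $g=0$, and for $n=1$ it means that $g$ has finite rank.

The small maps form a vector space. It contains every product $\beta(x_I)h(x_{I^c})$,
where $I\neq\emptyset$ is a set of variables, $\beta$ is a multilinear form and $h$ is
a multilinear map. Smallness is a version of finite partition rank, and the proofs of
the next two lemmas use devices familiar from that subject (cf.\ [CM]).

By a polynomial map on a vector space we mean a finite sum of restrictions of
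multilinear maps to the diagonal. The scalar polynomials form a domain $\cal O$, with
field of fractions $Q$. The polynomial maps to $W$ form a torsion-free
$\cal O$-module.
\psp

{\bf Lemma 3.1}. {\it If $g:U^n\to W$ is small, then
\begin{equation}\label{cr}
\Delta(x)g(x)=\sum_{r=1}^sp_r(x)g_r(x)
\end{equation}
with scalar polynomials $\Delta\neq0$ and $p_r$, where each $g_r$ is obtained from $g$
by fixing the value of at least one variable. In particular, the values of $g$ lie in
the span of the values of $g_1,\dots,g_s$.}
\psp

{\it Proof}. We construct successively polynomial maps
$$y_i(x)=\Delta_i(x)x_i+\sum_jp_{ij}(x)a_{ij},\qquad\Delta_i\neq0,\quad a_{ij}\in U,$$
on which all the given forms vanish. Substitute $y_1,\dots,y_{i-1}$ in the forms whose
last variable is the $i$th. This gives finitely many linear maps $U\to{\cal O}$. Choose
among them a basis $\ell_1,\dots,\ell_\rho$ of their $Q$-span, and choose
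$a_{i1},\dots,a_{i\rho}$ with $\Delta_i=\det(\ell_l(a_{ij}))\neq0$. Cramer's rule gives
the $p_{ij}$. Expanding $g(y_1,\dots,y_n)=0$, we obtain (\ref{cr}) with
$\Delta=\prod\Delta_i$. The last assertion follows by reducing (\ref{cr}) modulo the
span of the values of the $g_r$.$\qquad\Box$
\psp

{\bf Lemma 3.2}. {\it Let $n\geq1$, and let the multilinear maps
$g_1,\dots,g_r:U^n\to W$ be linearly independent modulo small maps. Then so are the
$\binom{2n}{n}r^2$ maps
$$g_i(x_I)\otimes g_j(x_{I^c}):U^{2n}\to W\otimes W,\qquad
I\subset\{1,\dots,2n\},\quad|I|=n.$$}

{\it Proof}. Let $E$ be the module of polynomial maps $U^{2n}\to W$, tensored with $Q$.
Let $E_0$ be the $Q$-span of the multilinear maps in fewer than $n$ of the variables,
constants included. We first show that the $g_i(x_I)$ are $Q$-independent modulo $E_0$.

Suppose that $\sum p_{I,i}\,g_i(x_I)=\sum q_sh_s$, where $p_{I,i},q_s\in\cal O$ and each
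$h_s$ is multilinear in fewer than $n$ variables. Fix $I$ and a point $a\in U^{2n}$. Put
$x_l=a_l+y_l$ for $l\in I$ and $x_l=a_l$ otherwise, and take the component multilinear
in $y_I$. A term in which some $y_l$ enters the scalar factor is small. The remaining
terms add up to $\sum_ip_{I,i}(a)g_i(y_I)$. Hence $p_{I,i}(a)=0$ for all $a$, as
required.

Polynomial maps that are independent over $Q$ take independent values outside the zero
set of a nonzero minor. So $E\otimes_QE$ embeds in the corresponding space of maps to
$W\otimes W$. If a linear combination $t$ of the maps in the lemma is small, then
(\ref{cr}) shows that $t\in E_0\otimes E+E\otimes E_0$. By the independence just
proved, all its coefficients vanish.$\qquad\Box$
\psp

A {\it generalized polynomial} on a Lie algebra $L$ is a multilinear map $L^n\to L$ given
by a linear combination of Lie monomials in the variables and in fixed elements of $L$,
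called constants. For a generalized polynomial $g(x,y,z_1,\dots,z_j)$ and
$t=\sum_ix_i\otimes y_i\in L\otimes L$, we write
$$g(t;z)=\sum_ig(x_i,y_i,z_1,\dots,z_j).$$

We use the following theorem of Grishkov [G2] and Razmyslov [R3]; see also [Pe]. If $L$
satisfies a nontrivial identity, then
\begin{equation}\label{gr}
\lim_{n\to\infty}\big(c_n(L)/n!\big)^{1/n}=0.
\end{equation}

{\bf Theorem 3.3}. {\it Let $L$ be an infinite-dimensional Lie algebra with a nontrivial
identity, and let $g_1,\dots,g_r$ be generalized polynomials, each in at least two
variables. Then there is a nonzero $t\in L\otimes L$ such that every $g_i(t;z)$ is small
as a function of $z$.}
\psp

{\it Proof}. Suppose that no such $t$ exists. Let $T\subset L$ be a set of $s\geq1$
elements containing all the constants of the $g_i$. Choose $e\geq1$ so that each monomial
of each $g_i$ has at most $e$ variables $z_l$ and at most $e$ occurrences of constants.

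Let ${\cal P}(n,l)$ be the span of the generalized monomials in $n$ variables with at most
$l$ occurrences of constants, all from $T$. By the Jacobi identity it is spanned by the
maps $h(u_1x_1,\dots,u_nx_n)$, where $h$ is an ordinary multilinear Lie polynomial and
the $u_i$ are words in $\ad T$ of total length at most $l$. Let $b(n,l)$ be the dimension
of ${\cal P}(n,l)$ modulo small maps. Then
\begin{equation}\label{up}
b(n,l)\leq2^{n+l}s^l\,c_n(L).
\end{equation}
Moreover $b(1,0)=1$, since $L$ is infinite-dimensional.

Apply Lemma 3.2 to representatives of a basis of ${\cal P}(n,l)$ modulo small maps, and
let $t(x)$ be a linear combination of the resulting maps $L^{2n}\to L\otimes L$. Suppose
that every $g_i(t(x);z)$ is small in $(x,z)$. Among the forms that witness this, consider
those involving only the variables $x$. At a common zero $x$ of these forms, every
$g_i(t(x);z)$ is small in $z$, so $t(x)=0$ by our supposition. Thus the map $t$ is small,
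and the linear combination is trivial. Counting dimensions, we obtain
\begin{equation}\label{rec}
\binom{2n}{n}b(n,l)^2\leq r\,b(2n+j,2l+e)\qquad\mbox{for some }0\leq j\leq e.
\end{equation}

Starting from $(n_0,l_0)=(1,0)$, we use (\ref{rec}) to define pairs $(n_i,l_i)$ with
$2^i\leq n_i\leq(e+1)2^i$ and $l_i\leq e2^i$. The numbers $\gamma_i=b(n_i,l_i)/n_i!$
satisfy
$$\gamma_0=1,\qquad\gamma_{i+1}\geq\gamma_i^2/(r\,n_{i+1}^e).$$
The series $\sum_i2^{-i}\log(r\,n_i^e)$ converges, so $2^{-i}\log\gamma_i$ is bounded below.
By (\ref{up}), there is $\varepsilon>0$ with $c_{n_i}(L)/n_i!\geq\varepsilon^{n_i}$ for all
$i$. This contradicts (\ref{gr}).$\qquad\Box$
\psp

{\bf Lemma 3.4}. {\it If $L$ is wild, then there are $u\in M^+(L)$, $w\in L$ and a linear
form $\lambda$ on $L$ such that
\begin{equation}\label{one}
\lambda(w)=1,\qquad u(x)=\lambda(x)w\quad\mbox{for all }x\in L.
\end{equation}}

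{\it Proof}. Let $M(L)=M_k(L)$. Apply Theorem 3.3 to
$$g_j=[\ad z_1\cdots\ad z_j(x),y],\qquad0\leq j\leq k.$$
Write the resulting tensor as $t=\sum x_i\otimes y_i$, with the $x_i$ independent and
$y_1\neq0$. By density, $\sum[v(x_i),y_i]\neq0$ for some $v\in M(L)$. So one of the
$g_j(t;z)$ is a nonzero small generalized polynomial.

Take a nonzero small generalized polynomial $g$ with the least possible number of
variables. This number is positive. Let $L^0\subset L$ be the common kernel of those
witnessing forms that involve only the first variable. For $a\in L^0$ the map $g(a,\cdot)$
is small, hence zero by minimality. Since $L^0$ has finite codimension, fixing the other
variables suitably gives a nonzero operator of finite rank in $M(L)$. By density, its
product with a suitable element of $M^+(L)$ has the form (\ref{one}).$\qquad\Box$

\section{Elements with Nilpotent Adjoint}

An element $y$ of a Lie algebra is a {\it sandwich} if $(\ad y)^2=0$, and a {\it Jordan
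element} if $(\ad y)^3=0$. The passage from such elements to Jordan algebras, and the use
of nilpotent scalars, follow the methods of Kostrikin and Zelmanov (cf.\ [Z2], [FL]). We
need the following known results.

\begin{itemize}
\item[(A)] The ideal generated by a sandwich is locally nilpotent [G1].

\item[(B)] Let $y\in L$ be a Jordan element and put $Y=\ad y$. Then $J=L/\ker Y^2$ is a
Jordan algebra under $\bar a\circ\bar b=\frac12\overline{[[a,y],b]}$. Each $Y^2a$ is a
Jordan element, and
$$(\ad Y^2a)^2=Y^2(\ad a)^2Y^2,\qquad U_{\bar a}\bar b=\tfrac14\overline{(\ad a)^2Y^2b},$$
where $U$ is the quadratic operator of $J$ [FGG]. If $y\neq0$ and $L$ is prime with no
nonzero sandwich, then $J$ is prime and nondegenerate [GG].

\item[(C)] Suppose that a nonzero prime nondegenerate Jordan algebra $J$ satisfies an
identity that fails in the free special Jordan algebra. Then its center $Z$ is a nonzero
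domain, and $Z^{-1}J$ is central simple over the fraction field of $Z$. It is either
finite-dimensional or the Jordan algebra of a nondegenerate symmetric bilinear form [Z1].

\item[(D)] A nonzero Jordan element $x\in(\ad x)^2L$ belongs to an $\mathfrak{sl}_2$-triple
$(x,h,x')$ such that $\ad h$ is diagonalizable with eigenvalues in $\{0,\pm1,\pm2\}$ [FL].

\item[(E)] Call $x$ {\it extremal} if $(\ad x)^2L\subset\K x$. A Lie algebra generated by
finitely many extremal elements is finite-dimensional [CSUW].
\end{itemize}

{\bf Lemma 4.1}. {\it Let $L$ be wild over $\K$, let $\lambda$ be as in (\ref{one}), and let
$A$ be a unital commutative $\K$-algebra. Fix $j\geq0$. Suppose that for every $n\geq1$ we
are given a Jordan element $v_n$ of $L\otimes A$ and $z_{n1},\dots,z_{nj}\in L$ with
\begin{equation}\label{big}
\big(\lambda(\ad z_{n1}\cdots\ad z_{nj}(v_n))\big)^n\neq0\quad\mbox{in }A.
\end{equation}
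Then the $v_n$ are not all sandwiches, and some wild algebra has a nonzero Jordan element.}
\psp

{\it Proof}. Put ${\cal A}=\prod_nA$. The sequence of the values of $\lambda$ in (\ref{big})
is not nilpotent in $\cal A$. Choose a homomorphism from $\cal A$ to a field $\K'$ that does
not kill it. The form $\lambda$ extends to a $\K'$-linear form on the Lie algebra
$\K'\otimes_{\cal A}\prod_n(L\otimes A)$, and (\ref{one}) holds there. Let $\fL$ be the quotient
of this algebra by the largest ideal contained in $\ker\lambda$.

The algebra $\fL$ satisfies $\varphi=0$ and (\ref{one}). It contains $L$, because
$\lambda(w)=1$. The image $v$ of $(v_n)$ is a nonzero Jordan element of $\fL$. A nonzero ideal
of $\fL$ is not killed by $\lambda$, so it contains $w$ by (\ref{one}), and hence contains $L$.
By (A) and Lemma 2.1(iv), $v$ is not a sandwich. This proves the first assertion.

Let $L'$ be the ideal of $\fL$ generated by $w$. Let $M'$ be the nonunital algebra of operators
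on $\fL$ generated by $\ad L'$. It contains $u$ and is normalized by $\ad\fL$. For $z\in\fL$, the
operator $u'=[u,\ad z]\in M'$ satisfies
\begin{equation}\label{up2}
u'(x)=\lambda([z,x])w-\lambda(x)[z,w].
\end{equation}
Taking $x=w$ gives $[z,w]\in M'w$. So $M'w$ is an ideal of $\fL$, and $M'w=L'$.

Applying $\lambda$ to (\ref{up2}) and using $\lambda=\lambda\circ u$, we get
$\lambda\circ\ad z\in\lambda\circ M'$. So the common kernel of the forms in $\lambda\circ M'$ is an
ideal of $\fL$ inside $\ker\lambda$, and it is zero. Consequently $M'x$ contains $w$ for every
$x\neq0$, and $L'$ is simple. Its centroid commutes with $u$, hence preserves $\K'w$, and so equals
$\K'$. By Lemma 2.1(iii), $L'$ is wild.

The centralizer of $L'$ in $\fL$ is an ideal not containing $L$, so $[v,L']\neq0$. The ideal of
$\K'v+L'$ generated by $v$ therefore contains $L'$. By (A), $(\ad v)^2x\neq0$ for some $x\in L'$.
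This element of $L'$ is a Jordan element by (B).$\qquad\Box$
\psp

{\bf Theorem 4.2}. {\it A wild algebra has no nonzero Jordan element.}
\psp

{\it Proof}. Suppose that $y\neq0$ is a Jordan element of a wild algebra $L$. We may assume that
$\K$ is algebraically closed. Let $M(L)=M_k(L)$, and let $\lambda$ be as in (\ref{one}). By (A), $L$
has no nonzero sandwich, so the Jordan algebra $J$ of (B) is nonzero, prime and nondegenerate. We
regard $Y^2$ as an injective map $J\to L$.

Multiplication by $\bar a$ in $J$ is induced by $\frac12\ad[a,y]$. Hence the polynomial $f$ of
(\ref{phi}) vanishes on the multiplication operators $R_a$ of $J$. The identity
$f(R_{a_1},\dots,R_{a_{d-1}})b=0$ fails in the free special Jordan algebra, as one sees from the
associative monomials ending in $b$. So (C) applies. Let $Z$ be the center of $J$.
\pse

{\it Claim}. Every $c\in Z$ is algebraic over $\K$.
\pse

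For each $N$, the element
$$a_N=\Big(\sum_{i=1}^Nc^i\otimes\theta_i\Big)\Big(\sum_{l=1}^Nc^l\otimes\theta'_l\Big)$$
is central in $J\otimes\Lambda_0$ and has square zero. So $U_{a_N}=0$, and by (B) the element
$Y^2a_N$ is a sandwich of $L\otimes\Lambda_0$.

Fix $j\leq k$. For $z=(z_1,\dots,z_j)\in L^j$, put $\ell_z=\lambda\circ\ad z_1\cdots\ad z_j$ and
$h_i(z)=\ell_z(Y^2c^i)$. Then
$$\ell_z(Y^2a_N)=\sum_{i,l\leq N}h_{i+l}(z)\,\theta_i\theta'_l.$$
The $n$th power of this element is nonzero exactly when its coefficient matrix has rank at least
$n$. By Lemma 4.1, the ranks of the Hankel matrices $(h_{i+l}(z))_{i,l\geq1}$ are therefore bounded
independently of $z$. By Kronecker's theorem, the series
$$\rho_z(s)=\sum_{i\geq2}h_i(z)s^{1-i}$$
are rational functions whose denominators have bounded degree.

Choose $z^0$ for which this degree is maximal, and let $z$ be arbitrary. Since $\rho_z$ is
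multilinear in $z$, the partial fraction coefficients of $\rho_{z^0+\tau(z-z^0)}$ are polynomials in
$\tau$. So for all but finitely many $\tau$, its denominator is divisible by the denominators of both
$\rho_{z^0}$ and $\rho_z$. By maximality, the denominator of $\rho_z$ divides that of $\rho_{z^0}$.

Thus a single nonzero polynomial $q(s)$ is a common denominator for all $z$ and all $j\leq k$. The
coefficient of $s^{-1}$ in $q\rho_z$ gives $\ell_z(Y^2(c^2q(c)))=0$. The forms $\ell_z$ span
$\lambda\circ M(L)$, which separates the points of the simple algebra $L$. Hence $c^2q(c)=0$, and the
claim is proved.
\pse

The domain $Z$ is thus isomorphic to $\K$, and $J=Z^{-1}J$. In both cases of (C), $J$ has a primitive
idempotent $e$ with $U_eJ=\K e$. By (B), the element $x=Y^2e\neq0$ satisfies $(\ad x)^2L=\K x$.

By (D), $L$ has a nontrivial finite $\mathbb Z$-grading. The homogeneous elements $b$ of nonzero
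degree are ad-nilpotent. They generate $L$, since the subalgebra they generate is an ideal. The span
of the extremal elements is stable under the automorphisms $\exp(\tau\ad b)$, hence under $\ad b$. So
it is a nonzero ideal and equals $L$. By (E), $L$ is locally finite-dimensional.

We finish by an ultraproduct argument (cf.\ [BS]). By Lemma 2.1(iv) and Levi's theorem, $L$ contains a
finite-dimensional simple subalgebra $\mathfrak s$. Every finite-dimensional subalgebra
$H\supset\mathfrak s$ has a simple quotient in which $\mathfrak s$ embeds. Substitution of the matrix
units $E_{12},\dots,E_{d,d+1}$ in a suitable order shows that
\begin{equation}\label{sl}
\mathfrak{sl}_{d+1}\mbox{ satisfies no nontrivial multilinear identity of degree }d.
\end{equation}
So these quotients have bounded rank, and hence bounded dimension. Take an ultraproduct of their
adjoint representations over the directed set of the subalgebras $H$. It is a nontrivial
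finite-dimensional representation of $L$ over an ultrapower of $\K$. This contradicts
Lemma 2.1(i).$\qquad\Box$

\section{Proof of the Main Theorem}

{\bf Theorem 5.1}. {\it There is no wild Lie algebra.}
\psp

{\it Proof}. Let $L$ be wild over $\K$. After extending scalars, we may assume that $\K$ is
algebraically closed and of cardinality greater than $\dim L$. Let $M(L)=M_k(L)$, and let $\lambda$ be
as in (\ref{one}).

For $0\neq a\in L$, the operator $\ad a$ has infinite rank, because the centralizer of $a$ is a proper
subalgebra. Fix such an $a$. Choose an ideal $\mathfrak m$ of $M^+(L)$ that contains all the operators
of finite rank in $M^+(L)$ and is maximal subject to $\ad a\notin\mathfrak m$. Any larger ideal contains
$\ad L$. So $R=M^+(L)/\mathfrak m$ is a simple associative algebra, possibly without identity. It
contains $L$ as a Lie subalgebra, and
\begin{equation}\label{R}
R=L+L^2+\cdots+L^k.
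\end{equation}
Products of elements of $L$ are now taken in $R$. The centroid of $R$ is a field extension of $\K$ whose
degree is less than the cardinality of $\K$, so it equals $\K$. By the density theorem, the algebra
${\cal E}=R\otimes R^{\rm op}$ is simple and acts faithfully on $R$.
\pse

{\it Claim 1}. For $a,b\in L$, if $ab=0$ then $ba=0$.
\pse

The element $y=[b,a]=ba$ of $L$ has square zero in $R$. So $(\ad y)^3=0$, and $y=0$ by Theorem 4.2.
\pse

{\it Claim 2}. There is a finite set $T\subset L$ such that the maps $x\mapsto(xa)_{a\in T}$ and
$x\mapsto(ax)_{a\in T}$ are injective on $L$.
\pse

Otherwise, by Claim 1, there are nonzero $a_1,a_2,\ldots\in L$ with $a_ia_l=0$ for $i\neq l$. For each
$i$ there is $j\leq k$ such that $\lambda(\ad z_1\cdots\ad z_j(a_i))$ is not identically zero. Passing to
a subsequence, we may take the same $j$ for all $i$. Since $\K$ is infinite, for every $n$ there are
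$z_{n1},\dots,z_{nj}$ that make this expression nonzero for all $i\leq n$. Put
$$v_n=\sum_{i=1}^na_i\otimes\theta_i\theta'_i\in L\otimes\Lambda_0.$$
Then $v_n^2=0$ in $R\otimes\Lambda_0$, so $v_n$ is a Jordan element, and (\ref{big}) holds. Lemma 4.1 now
contradicts Theorem 4.2.
\pse

An {\it $R$-monomial of arity} $i$ is a map $L^i\to R$ of the form
$$(z_1,\dots,z_i)\mapsto r_0z_1r_1\cdots z_ir_i,$$
with fixed coefficients in the unital hull of $R$. We say that a subspace of $R$ has {\it arity at most}
$j$ if it lies in the span of the values of finitely many $R$-monomials of arity at most $j$. For $j=-1$
this means that the subspace is zero.

The elements $e\in\cal E$ for which $e(R)$ has arity at most $j$ form a two-sided ideal ${\cal E}_j$. We
have ${\cal E}_{-1}=0$, and ${\cal E}_k=\cal E$ by (\ref{R}). Since $\cal E$ is simple, there is $j\geq0$ with
\begin{equation}\label{jump}
{\cal E}_{j-1}=0,\qquad{\cal E}_j=\cal E.
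\end{equation}

Choose finitely many $R$-monomials $g$ of arity at most $j$ whose values span a space containing $aRb$ for
all $a,b\in T$. Lifting their coefficients gives maps $\tilde g$ with values in $M(L)$. Apply Theorem 3.3 to
the generalized polynomials
$$(x,y,z,z')\mapsto\big(\ad x\circ\tilde g(z)\circ\ad y\big)(z').$$
We obtain $t=\sum x_i\otimes y_i\neq0$ such that, for each $g$, the map
$$(z,z')\mapsto\sum_i\big(\ad x_i\circ\tilde g(z)\circ\ad y_i\big)(z')$$
is small. Let $z$ be a common zero of those witnessing forms that do not involve $z'$. Then the operator
$\sum_i\ad x_i\circ\tilde g(z)\circ\ad y_i$ has finite rank, so its image in $R$ is zero. Hence the map
$z\mapsto\sum_ix_i\,g(z)\,y_i$ with values in $R$ is small. By Lemma 3.1, its values span a space of arity at
most $j-1$.

It follows that $\sum_ix_ia\otimes by_i\in{\cal E}_{j-1}$ for all $a,b\in T$. These tensors vanish by
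(\ref{jump}). Claim 2 then gives $t=0$, a contradiction.$\qquad\Box$
\psp

We recall Cartan's theorem in its algebraic form (cf.\ [C], [Gu]). Let $L$ be an infinite-dimensional Lie
algebra over an algebraically closed field $\K$. Suppose that $L_0$ is a maximal subalgebra of finite
codimension that contains no nonzero ideal of $L$. Then the completion of $L$ with respect to (\ref{fil}) is
one of ${\cal W}_n(\K)$, ${\cal S}_n(\K)$, ${\cal H}_n(\K)$, ${\cal K}_n(\K)$, or the extension of
${\cal S}_n(\K)$ or ${\cal H}_n(\K)$ by the Euler vector field.
\psp

{\bf Theorem 5.2 (Main Theorem)}. {\it For a simple Lie algebra $L$, the conditions (1)--(5) of Section 1 are
equivalent. In (5), $n\leq2d+1$ if $L$ satisfies a nontrivial identity of degree $d$. If the conditions fail,
then $c_{m+1}(L)\geq\sqrt{m!}$ for all $m$.}
\psp

{\it Proof}. (1)$\Rightarrow$(5). Choose a multilinear identity $\varphi=0$ of $L$ that is not a consequence of
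(\ref{an}). Its degree is at least 3, since $L$ is not abelian. Assume that $\dim_CL=\infty$. By Theorem 5.1,
there is a field $\K\supset C$ such that the simple algebra $\K\otimes_CL$ has a proper subalgebra of finite
codimension. We may take $\K$ algebraically closed and the subalgebra maximal, and apply Cartan's theorem. The
two extensions by the Euler field have a closed ideal of codimension one, so they contain no dense perfect
subalgebra. This proves (5).

In the second case of (5), the completion satisfies the multilinear identities of $L$ by continuity. It contains
$\mathfrak{sl}_{\lfloor n/2\rfloor}$. So (\ref{sl}) gives $n\leq2d+1$.
\pse

(5)$\Rightarrow$(4). If $\dim_CL=n<\infty$, the adjoint representation embeds $L$ in
$\mathfrak{gl}_n(C)\subset{\cal W}_n(C)$. The other case is clear.
\pse

(4)$\Rightarrow$(2) and (3). These implications are well known. Give degree $i$ to the vector fields whose
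coefficients are homogeneous of degree $i+1$. Any $N=n^2+2n+1$ independent homogeneous fields have positive total
degree. So the left side of (\ref{st}) always vanishes at the origin. It is a multidifferential operator with
constant coefficients, hence it vanishes identically.

A multilinear Lie polynomial of degree $m$ in the fields $x_i=\sum_ax_i^a\partial_{t_a}$ is a fixed $\F$-linear
combination of the expressions
$$\Big(\prod_{i=1}^m\partial^{\alpha_i}x_i^{a_i}\Big)\partial_{t_b},\qquad\sum_i|\alpha_i|=m-1.$$
There are at most $n^{m+1}2^{(n+1)m}$ of them, which proves (3).
\pse

Finally, suppose that (1) fails. Then every identity of $L$ holds in the semidirect product of $\fn$ with the
module $U(\fn)$, since this algebra satisfies (\ref{an}). So a multilinear associative polynomial that vanishes on
$\ad L$ is zero in $U(\fn)$.

The standard polynomial of even degree is a nonzero multiple of the Pfaffian of $([x_i,x_j])$ in $U(\fn)$. As
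(\ref{st}) for $N$ implies (\ref{st}) for $N+1$, condition (2) fails. Moreover, $c_{m+1}(L)$ is at least the
dimension of the multilinear part of degree $m$ in $U(\fn)$. This dimension is the number of $\sigma\in S_m$ with
$\sigma^2=1$. It equals the sum of the degrees of the irreducible characters of $S_m$, and so is at least
$\sqrt{m!}$. In particular, (3) fails.$\qquad\Box$
\psp

{\bf Corollary 5.3}. {\it Let ${\bf V}$ be a variety of Lie algebras over $\F$ that does not contain ${\bf AN}_2$.

(i) Every simple algebra in ${\bf V}$ has the same identities as a split finite-dimensional simple Lie algebra, or
as one of ${\cal W}_n(\F)$, ${\cal S}_n(\F)$, ${\cal H}_n(\F)$, ${\cal K}_n(\F)$. Only finitely many subvarieties of
${\bf V}$ are generated by a simple algebra.

(ii) Every nonzero finitely generated algebra in ${\bf V}$ has a nonzero homomorphism to some ${\cal W}_n(\K)$.}
\psp

{\it Proof}. Extension of scalars and completion do not change the multilinear identities. So (i) follows from
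condition (5), the finiteness being a consequence of (\ref{sl}). In (ii), the quotient by a maximal ideal is
one-dimensional or simple, and in the second case condition (4) applies.$\qquad\Box$

\vspace{0.7cm}

\noindent{\Large\bf References}

\begin{description}

\item[{[BS]}] Yu. A. Bahturin and H. Strade, Locally finite-dimensional simple Lie algebras,
{\it Mat. Sb.} {\bf 185} (1994), no. 2, 3--32.

\item[{[C]}] \'E. Cartan, Les groupes de transformations continus, infinis, simples,
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 26} (1909), 93--161.

\item[{[CM]}] A. Cohen and G. Moshkovitz, Partition and analytic rank are equivalent over large fields,
{\it Duke Math. J.} {\bf 172} (2023), 2433--2470.

\item[{[CSUW]}] A. M. Cohen, A. Steinbach, R. Ushirobira and D. Wales, Lie algebras generated by extremal
elements, {\it J. Algebra} {\bf 236} (2001), 122--154.

\item[{[DZ]}] D. \v{Z}. Djokovic and K. Zhao, Generalized Cartan type S Lie algebras in characteristic 0,
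{\it J. Algebra} {\bf 193} (1997), 144--179.

\item[{[F]}] D. R. Farkas, Poisson polynomial identities, {\it Comm. Algebra} {\bf 26} (1998), 401--416.

\item[{[FL]}] A. Fern\'andez L\'opez, {\it Jordan Structures in Lie Algebras}, Math. Surveys Monogr.
{\bf 240}, AMS, 2019.

\item[{[FGG]}] A. Fern\'andez L\'opez, E. Garc\'{\i}a and M. G\'omez Lozano, The Jordan algebras of a Lie
algebra, {\it J. Algebra} {\bf 308} (2007), 164--177.

\item[{[GG]}] E. Garc\'{\i}a and M. G\'omez Lozano, An elemental characterization of strong primeness in Lie
algebras, {\it J. Algebra} {\bf 312} (2007), 132--141.

\item[{[GW]}] R. Goodman and N. R. Wallach, {\it Symmetry, Representations, and Invariants}, Springer, 2009.

\item[{[G1]}] A. N. Grishkov, Local nilpotency of an ideal of a Lie algebra generated by second-order elements,
{\it Sibirsk. Mat. Zh.} {\bf 23} (1982), no. 1, 181--182.

\item[{[G2]}] A. N. Grishkov, On the growth of varieties of Lie algebras, {\it Mat. Zametki} {\bf 44} (1988),
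51--54.

\item[{[Gu]}] V. Guillemin, Infinite dimensional primitive Lie algebras, {\it J. Differential Geom.} {\bf 4}
(1970), 257--282.

\item[{[J]}] N. Jacobson, {\it Lie Algebras}, Interscience, 1962.

\item[{[K]}] I. Kaplansky, Rings with a polynomial identity, {\it Bull. Amer. Math. Soc.} {\bf 54} (1948),
575--580.

\item[{[M]}] O. Mathieu, Classification of simple graded Lie algebras of finite growth, {\it Invent. Math.}
{\bf 108} (1992), 455--519.

\item[{[O]}] J. M. Osborn, New simple infinite-dimensional Lie algebras of characteristic 0, {\it J. Algebra}
{\bf 185} (1996), 820--835.

\item[{[P]}] D. S. Passman, Simple Lie algebras of Witt type, {\it J. Algebra} {\bf 206} (1998), 682--692.

\item[{[Pe]}] V. Petrogradsky, Schreier's type formulae and two scales for growth of Lie algebras and groups,
arXiv:2202.01939.

\item[{[PR]}] G. A. Pogudin and Yu. P. Razmyslov, Prime Lie algebras satisfying the standard Lie identity of
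degree 5, arXiv:1507.06675.

\item[{[R1]}] Yu. P. Razmyslov, Simple Lie algebras satisfying the standard Lie identity of degree 5,
{\it Math. USSR-Izv.} {\bf 26} (1986), 553--590.

\item[{[R2]}] Yu. P. Razmyslov, Simple Lie algebras in varieties generated by Lie algebras of Cartan type,
{\it Math. USSR-Izv.} {\bf 31} (1988), 541--573.

\item[{[R3]}] Yu. P. Razmyslov, {\it Identities of Algebras and Their Representations}, Transl. Math. Monogr.
{\bf 138}, AMS, 1994.

\item[{[Sh]}] A. L. Shmel'kin, Wreath products of Lie algebras and their application in the theory of groups,
{\it Trudy Moskov. Mat. Obshch.} {\bf 29} (1973), 247--260.

\item[{[SX]}] Y. Su and X. Xu, Structure of divergence-free Lie algebras, arXiv:math/0005286.

\item[{[SXZ]}] Y. Su, X. Xu and H. Zhang, Derivation-simple algebras and the structures of generalized Lie
algebras of Witt type, arXiv:math/0001178.

\item[{[V]}] I. B. Volichenko, On the variety of Lie algebras ${\bf AN}_2$ over a field of characteristic zero,
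{\it Dokl. Akad. Nauk BSSR} {\bf 25} (1981), 1063--1066.

\item[{[X]}] X. Xu, New generalized simple Lie algebras of Cartan type over a field with characteristic 0,
{\it J. Algebra} {\bf 224} (2000), 23--58.

\item[{[Z1]}] E. I. Zelmanov, On prime Jordan algebras II, {\it Sibirsk. Mat. Zh.} {\bf 24} (1983), no. 1,
89--104.

\item[{[Z2]}] E. I. Zelmanov, Lie algebras with an algebraic adjoint representation, {\it Mat. Sb.} {\bf 121}
(1983), 545--561.

\end{description}
\end{document}
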